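\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb, amsmath, amsfonts}
\usepackage{geometry}

\title[Degree bounds for crepant birational maps]{Degree bounds for crepant birational maps of rationally connected log Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Mob}{\operatorname{Mob}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
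\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that if two rationally connected klt log Calabi--Yau pairs are crepant birational, then they are related by a crepant birational map whose degree is bounded in terms of their dimension, index and degree. The group of crepant birational self-maps of such a pair is generated by elements of bounded degree. It follows that, for each dimension and index, crepant birational equivalence of these pairs is decidable.
\end{abstract}
\maketitle

\section{Introduction}

The ground field is $\Cc$ unless another one is specified.

A projective pair $(X,B)$ is \emph{log Calabi--Yau} if $l(K_X+B)\sim 0$ for some positive integer $l$. It then carries a rational $l$-canonical form with divisor $-lB$, unique up to a scalar. A birational map between two such pairs is \emph{crepant} if it preserves this form up to a scalar, or equivalently, if it preserves all log discrepancies. The crepant birational self-maps form a group $\Bir(X,B)$.

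Let $H$ and $H'$ be very ample divisors on $d$-dimensional varieties $X$ and $X'$. The \emph{degree} of a birational map $\phi\colon X\dashrightarrow X'$ is the degree of its graph, that is, $(p^*H+q^*H')^d$ for a common resolution $p\colon W\to X$, $q\colon W\to X'$.

A boundedness theorem places a class of varieties in finitely many families. To complete their birational classification, one must also know which members are birational to each other. This leads to the following question.

\begin{ques}\label{ques}
Consider a bounded family of polarized varieties or pairs.
\begin{enumerate}
\item If two members are birational, are they related by a map of bounded degree?
\item Are their groups of birational self-maps generated by elements of bounded degree?
\item Is there an algorithm which decides whether two members are birational?
\end{enumerate}
\end{ques}

Part (3) is a case of the birationality problem, see \cite{Poo14}. Birationality by a map of given degree can be decided \cite{Tru18}, so the difficulty lies in part (1). Canonical models give positive answers for varieties of general type. For rationally connected varieties without boundary, (1) fails by \cite{HPT18}. Part (2) holds for $\Pp^2$ by the Noether--Castelnuovo theorem, and fails for $\Pp^d$ with $d\geq 3$ by Hudson and Pan \cite{Pan99}. For log Calabi--Yau pairs, Corti and Kaloghiros \cite{CK16} factor crepant maps into Sarkisov links, but with no bound on the links.

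We answer all three parts for rationally connected klt log Calabi--Yau pairs in every dimension. Denote by $\cP(d,l,r)$ the set of triples $(X,B,H)$ such that
\begin{itemize}
\item $X$ is a rationally connected normal projective variety of dimension $d$,
\item $(X,B)$ is klt, $B\geq 0$, and $l(K_X+B)\sim 0$, and
\item $H$ is a very ample divisor class with $H^d\leq r$.
\end{itemize}

\begin{thm}\label{thm main}
Given positive integers $d,l,r$, there is a number $C$ with the following properties for every $(X,B,H)\in\cP(d,l,r)$.
\begin{enumerate}
\item If $(X',B',H')\in \cP(d,l,r)$ is crepant birational to $(X,B)$, then there is a crepant birational map $X\dashrightarrow X'$ of degree at most $C$.
\item $\Bir(X,B)$ is generated by its elements of degree at most $C$.
\item Up to isomorphism, at most $C$ triples in $\cP(d,l,r)$ are crepant birational to $(X,B)$.
\end{enumerate}
\end{thm}

In particular, crepant birational equivalence is a constructible relation on $\cP(d,l,r)$. Rational connectedness cannot be omitted (Remark~\ref{rem abelian}).

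\begin{cor}\label{cor decidable}
For each $d$ and $l$ there is an algorithm which decides whether two given rationally connected projective klt pairs over $\overline{\Qq}$, of dimension $d$ and with $l(K_X+B)\sim 0$, are crepant birational.
\end{cor}

No bound on the degree of the input is required. Our constants are not effective, so we prove that the algorithm exists for each $(d,l)$ without making it explicit.

\begin{cor}\label{cor cremona}
Let $D,D'\subset\Pp^d$ be irreducible hypersurfaces of degree $e>d+1$ such that $(\Pp^d,\frac{d+1}{e}D)$ and $(\Pp^d,\frac{d+1}{e}D')$ are canonical. If some Cremona transformation takes $D$ to $D'$, then so does one whose degree is bounded in terms of $d$ and $e$.
\end{cor}

The pairs considered here are bounded up to isomorphism in codimension one by Birkar--Di Cerbo--Svaldi \cite{BDCS20}; see also Han--Jiang \cite{HJ22} and Birkar \cite{Bir23b}. The closest earlier results on maps between them concern the Morrison--Kawamata--Totaro cone conjecture. Totaro \cite{Tot10} proved it for surface pairs, and the recent preprint \cite{RC26} studies it for rationally connected pairs. Finiteness of polarized models of bounded degree was obtained by Szendr\H{o}i \cite{Sze99} for Calabi--Yau threefolds and by Serebrennikov \cite{Ser26} in all dimensions. These statements concern one pair at a time, whereas Theorem~\ref{thm main} is uniform over $\cP(d,l,r)$. We use neither the cone conjecture nor abundance.

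The geometric core of Theorem~\ref{thm main} is a factorization of Noether--Castelnuovo type.

\begin{thm}\label{thm factor}
Given positive integers $d,l,r$, there is an integer $r'\geq r$ such that every crepant birational map between members of $\cP(d,l,r)$ is a composition of crepant birational maps of degree at most $r'$ between members of $\cP(d,l,r')$.
\end{thm}

We deduce it from a statement about divisors, which holds for generalized pairs with no condition on the index. A \emph{$v$-chain} is a sequence of big Weil divisors $N_0,\dots,N_k$ such that $\vol(N_{i-1}+N_i)\leq v$ for all $i$.

\begin{thm}\label{thm chain}
Given a positive integer $d$ and positive real numbers $\epsilon,v$, there is a number $v'$ with the following property. Suppose that
\begin{enumerate}
\item $X$ is a rationally connected $\Qq$-factorial projective variety of dimension at most $d$,
\item $(X,B+\bM)$ is an $\epsilon$-lc g-pair with $K_X+B+\bM_X\sim_\Qq 0$, and
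\item $N$ and $N'$ are big Weil divisors on $X$ of volume at most $v$.
\end{enumerate}
Then $N$ and $N'$ are joined by a $v'$-chain.
\end{thm}

The proof is by induction on the dimension. It uses two devices of Han and Jiang \cite{HJ22}. One is to pass to a generalized log Calabi--Yau pair on the base of a Fano type fibration. The other is to extract a non-canonical divisor when $K_X$ is pseudo-effective, and to contract it afterwards in a family. Different fibrations are connected by the geography of models, as in Hacon and M\textsuperscript{c}Kernan's proof of the Sarkisov program \cite{HM13}. The new point is that chains lift from the base of each fibration, and that the lifts along neighbouring fibrations meet, with bounds independent of the number of fibrations crossed.

\section{Preliminaries}

A \emph{contraction} is a projective morphism of normal varieties with connected fibers. A birational map is a \emph{birational contraction} if its inverse contracts no divisor, and is \emph{small} if neither it nor its inverse does. In each proof, a quantity is called \emph{bounded} if it is bounded above in terms of the numbers fixed in the statement.

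\subsection{Divisors and volumes}\label{sec volumes}

Weil divisors have integer coefficients. For $\Qq$-Cartier $\Qq$-divisors, $D\preceq D'$ means that $D'-D$ is pseudo-effective; it implies $\vol(D)\leq\vol(D')$. The pushforward of $D$ by a birational contraction $X\dashrightarrow Y$ is written $D_Y$. We have $\vol(D)\leq \vol(D_Y)$, with equality for small maps. We identify divisors on varieties related by a small map. On a point, the zero divisor is regarded as big of volume $1$.

If $|N|$ defines a birational map, $\Mob(N)$ denotes a general member of its moving part. It is reduced, its volume is at least $1$, and $\Mob(N)+\Mob(N')\preceq\Mob(N+N')$.

For nef divisors $P,Q$ on a $d$-dimensional variety with $P^d>0$, Siu's inequality \cite[Theorem~2.2.15]{Laz04} gives
\begin{equation}\label{eq siu}
Q\preceq d\,\frac{Q\cdot P^{d-1}}{P^d}\,P .
\end{equation}
Applied on a common resolution, it shows that a composition of two birational maps of bounded degree has bounded degree.

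Suppose that $X_0$ admits birational contractions to $(X,H)$ and $(X',H')$. Let $N,N'$ be the strict transforms on $X_0$ of general members of $|H|,|H'|$. Pushing forward from a common resolution gives
\begin{equation}\label{eq degree}
\deg(X\dashrightarrow X')\leq\vol(N+N').
\end{equation}

\subsection{Log Calabi--Yau g-pairs}\label{sec gpair}

A \emph{g-pair} $(X,B+\bM)$ consists of a normal projective variety $X$, a $\Qq$-divisor $B\geq 0$, and a b-divisor $\bM$ given by a nef $\Qq$-Cartier $\Qq$-divisor on a birational model, such that $K_X+B+\bM_X$ is $\Qq$-Cartier. Log discrepancies $a(E,X,B+\bM)$ and the klt and $\epsilon$-lc conditions are as in \cite{BZ16}. The g-pair is \emph{logCY} if $K_X+B+\bM_X\sim_\Qq 0$.

On a klt g-pair, any finite set of exceptional divisors of log discrepancy at most $1$ is the set of exceptional divisors of a $\Qq$-factorial crepant model \cite[Lemma~4.5]{BZ16}.

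\begin{defn}
A variety $X$ is \emph{of $\epsilon$-CY type} if it is $\Qq$-factorial and underlies an $\epsilon$-lc logCY g-pair $(X,B+\bM)$.
\end{defn}

Such an $X$ is $\epsilon$-lc and $-K_X$ is pseudo-effective. The property passes to $\Qq$-factorial targets of birational contractions.

Let $N$ be a big $\Qq$-divisor on $X$ and let $s\geq 0$ be rational. For small rational $\eta>0$,
\[
\eta(N+sK_X)\sim_\Qq K_X+(1-\eta s)(B+\bM_X)+\eta N\sim_\Qq K_X+A+\Delta,
\]
where $A$ is ample and $(X,A+\Delta)$ is klt. One can use the same $\eta$ and $A$ for finitely many choices of $(N,s)$. Hence \cite{BCHM10} applies to these divisors and to their convex hulls. In particular, if $N+sK_X$ is pseudo-effective, it has a good minimal model.

We use the canonical bundle formula in the following form \cite[Theorem~1.4]{Fil20}. Let $f\colon X\to Z$ be a contraction. Suppose that $(X,B+\bM)$ is klt over the generic point of $Z$ and that $K_X+B+\bM_X\sim_\Qq f^*L$. Then there is a g-pair $(Z,D+\bN)$ with $K_Z+D+\bN_Z\sim_\Qq L$. Moreover, if $E$ and $w$ are prime divisors over $X$ and $Z$ with $\ord_E|_{\Cc(Z)}=b\cdot\ord_w$ and $b>0$, then
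\begin{equation}\label{eq cbf}
a(w,Z,D+\bN)\leq \frac{1}{b}\,a(E,X,B+\bM).
\end{equation}
In this situation we call $w$ the \emph{restriction} of $E$.

\subsection{Contractions of Fano type}\label{sec FT}

Let $Y$ be of $\epsilon$-CY type. A contraction $Y\to Z$ is \emph{of Fano type} if $-K_Y$ is big over $Z$. Equivalently, $-(K_Y+\Theta)$ is ample over $Z$ for some klt pair $(Y,\Theta)$. Every divisor on $Y$ which is pseudo-effective over $Z$ then has a good minimal model over $Z$.

If such a contraction factors as $Y\xrightarrow{f} T\to Z$ with $T$ $\Qq$-factorial, then $-K_T$ is big over $Z$. Indeed, for a small ample $\Qq$-divisor $A$ on $T$ there is a klt pair $(Y,\Theta')$ with $K_Y+\Theta'\sim_{\Qq,Z}-f^*A$. The canonical bundle formula gives $-K_T\sim_{\Qq,Z}A+D+\bN_T$.

\subsection{Boundedness}

The following theorem collects results of Birkar. They hold over any algebraically closed field of characteristic $0$.

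\begin{thm}\label{thm birkar}
Given $d$ and $\epsilon>0$, there are positive integers $m,v_0,I$ and rational numbers $\tau,\delta\in(0,1)$ such that the following hold for every $\epsilon$-lc logCY g-pair $(X,B+\bM)$ of dimension at most $d$ with $K_X$ $\Qq$-Cartier.
\begin{enumerate}
\item If $N$ is a big $\Qq$-Cartier Weil divisor, then $|mN|$ defines a birational map and $-K_X\preceq (d+1)mN$.
\item If $-K_X$ is big, then $\vol(-K_X)\leq v_0$, and $(X,B+\tau\Delta+\bM)$ is klt for all $0\leq\Delta\sim_\Qq -K_X$.
\item If $X\to Z$ is a contraction with $-K_X$ big over $Z$, then the induced logCY g-pair on $Z$ is $\delta$-lc.
\item If $X$ is rationally connected, then it has a big Weil divisor of volume at most $v_0$.
\item If $X$ is rationally connected and $K_X\equiv 0$, then $IK_X\sim 0$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), apply \cite[Theorem~1.1]{Bir23a} to a minimal model of $N$ on a small $\Qq$-factorialization. This shows that $|mN|$ is birational. Take a resolution $W$ on which its moving part $G$ is free. By Kawamata--Viehweg vanishing, $h^0(K_W+jG)$ is a non-zero polynomial in $j\geq 1$ of degree at most $d$. So it is positive for some $j\leq d+1$, and the second claim follows by pushing forward.

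Statement (2) follows from \cite[Theorems~2.3 and 2.4]{Bir22} with the base a point. Statement (3) is the version for g-pairs of \cite[Theorem~1.1]{Bir23b}, proved in the same paper. Statement (4) follows from \cite[Theorem~1.7]{Bir23b}; for fixed index see \cite[Theorem~1.3]{HJ22}. Statement (5) is \cite[Corollary~1.8]{Bir23b}.
\end{proof}

When finitely many values of $\epsilon$ occur in one proof, we use a common $m$ and $v_0$. If $X\dashrightarrow Y$ is a birational contraction between varieties of $\epsilon$-CY type and $N$ is a big Weil divisor on $Y$, we denote by $N^\sharp$ the strict transform of $\Mob(mN)$ on $X$. It is a big Weil divisor, and
\begin{equation}\label{eq sharp}
(N^\sharp)_Y\preceq mN .
\end{equation}

\begin{thm}[{\cite[Corollary~1.6]{Bir23a}}]\label{thm polarized}
Fix $d,l,v$. Consider $d$-dimensional projective klt pairs $(X,B)$ with $l(K_X+B)\sim 0$, and nef and big Weil divisors $G\geq 0$ with $\vol(G)\leq v$. Then the couples $(X,\Supp(B+G))$ form a bounded family.
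\end{thm}

\section{Proofs of main theorems}

\subsection{Divisors on Fano type fibrations}

Call a contraction $f\colon Y\to Z$ \emph{neat} if $Y$ and $Z$ are $\Qq$-factorial and no prime divisor of $Y$ is mapped into a subset of codimension at least $2$. For neat $f$, the pullback of a Weil divisor is a Weil divisor. The prime divisors of $Z$ are then exactly the restrictions of the prime divisors of $Y$.

\begin{lem}\label{lem neat}
Let $Y$ be of $\epsilon$-CY type and let $Y\to Z_0$ be a contraction of Fano type. Then there are a small birational map $Y\dashrightarrow Y'$ over $Z_0$ and a factorization $Y'\to Z\to Z_0$ such that $Y'\to Z$ is neat and of Fano type, and $Z\to Z_0$ is birational. The variety $Z$ is of $\delta$-CY type.
\end{lem}

\begin{proof}
The restrictions to $\Cc(Z_0)$ of the prime divisors of $Y$ include all prime divisors of $Z_0$, and finitely many others. By \eqref{eq cbf}, they have log discrepancy at most $1$ for the induced $\delta$-lc g-pair on $Z_0$. Let $Z\to Z_0$ be a $\Qq$-factorial crepant model whose prime divisors are exactly these restrictions.

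Let $A$ be very ample on $Z$, and let $G$ be its pullback by $Y\dashrightarrow Z$. By the choice of $Z$, the system $|G|$ has no fixed part, and $G$ and $A$ have the same section ring over $Z_0$. So a $G$-MMP over $Z_0$ contracts no divisor, and the ample model of $G$ over $Z_0$ is $Z$. Take $Y'$ to be the resulting good minimal model.
\end{proof}

We call $Y'\to Z$ a \emph{neat model} of $Y\to Z_0$, and write $Y$ again for $Y'$. The next lemma is a variant of the volume bounds for Fano fibrations in \cite{Jia18,Bir22}. It does not require the divisor on the base to be ample.

\begin{lem}\label{lem volume}
Fix $d,\epsilon,v$. Let $Y$ be of $\epsilon$-CY type with $\dim Y\leq d$, and let $f\colon Y\to Z$ be a neat contraction of Fano type with $\dim Z<\dim Y$. Let $A$ be a big Weil divisor on $Z$ with $\vol(A)\leq v$. Then $-K_Y+f^*A$ is big and has bounded volume.
\end{lem}

\begin{proof}
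The divisor $-K_Y+kf^*A$ is big for $k\gg0$, and $-K_Y$ is pseudo-effective. Hence $-K_Y+f^*A$ is big. Put $n=\dim Y$ and $e=\dim Z$. By Theorem~\ref{thm birkar}(2) we may assume $e>0$. By Theorem~\ref{thm birkar}(3), $Z$ is of $\delta$-CY type.

Let $z\in Z$ be a general point. Let $\pi$ be its blow-up and $w$ the divisor over $z$. We first show that
\begin{equation}\label{eq width}
\mu w\preceq \pi^*A\quad\Longrightarrow\quad \mu\leq m^{e-1}v .
\end{equation}
Let $V$ be a common resolution of $Z$ and a minimal model of $A$, on which the moving part $G$ of $|mA|$ is free. Let $P$ be the nef pullback of $A$ from the minimal model. Then $G\preceq mP$ and $P^e\leq v$. As $z$ is general, we may regard it as a point of $V$. On the blow-up of $V$ at $z$, the divisor $P-\mu w$ is pseudo-effective and $G-w$ is nef. Therefore
\[
0\leq (P-\mu w)\cdot(G-w)^{e-1}=P\cdot G^{e-1}-\mu\leq m^{e-1}v-\mu,
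\]
which proves \eqref{eq width}.

Let $F=f^{-1}(z)$, so that $\vol(-K_F)\leq v_0$. Suppose that
\[
\vol(-K_Y+f^*A)>\binom{n}{e}\lambda^e v_0
\]
for a rational number $\lambda>0$. The sheaves $\mathcal I_F^j/\mathcal I_F^{j+1}$ are trivial bundles on $F$. Counting sections therefore gives $0\leq\Delta\sim_\Qq -K_Y+f^*A$ with $\mult_F\Delta\geq\lambda$.

Let $(Y,B+\bM)$ be $\epsilon$-lc and logCY, and consider the g-pair
\[
\big(Y,\ (1-\tau)B+\tau\Delta+(1-\tau)\bM\big).
\]
By Theorem~\ref{thm birkar}(2) on the geometric generic fiber, it is klt over the generic point of $Z$. Its log canonical divisor is $\Qq$-linearly equivalent to $\tau f^*A$. We obtain a g-pair $(Z,D+\bN)$ with $K_Z+D+\bN_Z\sim_\Qq\tau A$.

The divisor obtained by blowing up $F$ has log discrepancy at most $e-\tau\lambda$, and restricts to $w$ with $b=1$. So $a(w,Z,D+\bN)\leq e-\tau\lambda$ by \eqref{eq cbf}. Since $a(w,Z,0)=e$, $D\geq0$, and the traces of $\bN$ are pseudo-effective, we get
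\[
\tau\lambda w\preceq\pi^*(\tau A-K_Z)\preceq \big(1+(d+1)m\big)\pi^*A .
\]
The second inequality is Theorem~\ref{thm birkar}(1). By \eqref{eq width}, $\lambda$ is bounded.
\end{proof}

\begin{lem}\label{lem descend}
Fix $d,\epsilon$. Let $f\colon Y\to Z$ be as in Lemma~\ref{lem volume}. Let $N$ be a Weil divisor on $Y$ and $s>0$ a rational number such that $N+sK_Y\sim_{\Qq,Z}0$. Then $q(N+sK_Y)\sim f^*A$ for a Weil divisor $A$ on $Z$ and a bounded positive integer $q$.
\end{lem}

\begin{proof}
Let $F$ be the geometric generic fiber. Write $s=p/q_1$ in lowest terms, and choose integers $\alpha,\beta$ with $\alpha p+\beta q_1=1$. The Weil divisor $\alpha N|_F-\beta K_F$ is $\Qq$-linearly equivalent to $-K_F/q_1$. By Theorem~\ref{thm birkar}(1), its volume is at least $m^{-d}$. As $\vol(-K_F)\leq v_0$ and $\dim F>0$, the integer $q_1$ is bounded.

The Weil divisor $(q_1N+pK_Y)|_F$ is torsion, say of order $q_2$. It defines a connected cover $\widetilde F\to F$ of degree $q_2$ which is \'etale in codimension one. The pullback g-pair is again $\epsilon$-lc and logCY. Hence
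\[
v_0\geq\vol(-K_{\widetilde F})=q_2\vol(-K_F)\geq q_2m^{-d},
\]
and $q_2$ is bounded.

Thus $q_1q_2(N+sK_Y)$ is linearly equivalent to a vertical Weil divisor. Being $\Qq$-linearly trivial over $Z$, this divisor equals $f^*A'$ for a $\Qq$-divisor $A'$. By \eqref{eq cbf} and Theorem~\ref{thm birkar}(3), each component of $f^*w$ has multiplicity at most $1/\delta$, for every prime divisor $w$ on $Z$. So $\lfloor 1/\delta\rfloor!\,A'$ is a Weil divisor.
\end{proof}

\subsection{Contracting a non-canonical divisor}

The following is a version for volumes of \cite[Lemma~3.2]{HJ22}.

\begin{lem}\label{lem contract}
Fix $d,I,v$. Let $h\colon X_1\to X$ be a birational morphism of $d$-dimensional $\Qq$-factorial projective varieties with a single exceptional divisor $E$. Suppose that $(X_1,bE)$ is klt, $b>0$, and $I(K_{X_1}+bE)\sim 0$. Let $G$ be a Weil divisor on $X_1$ such that $|G|$ is birational without fixed part and $\vol(G)\leq v$. Then $\vol(h_*G)$ is bounded.
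\end{lem}

\begin{proof}
Take $G$ general in its linear system. A minimal model $X_2$ of $G$ is isomorphic to $X_1$ in codimension one. By Theorem~\ref{thm polarized}, $(X_2,E+G)$ belongs to a bounded family.

After stratifying and taking finite covers of the base, we obtain finitely many log smooth families over smooth connected bases with the following property. Each $(X_2,E+G)$ has a log resolution $W$, with reduced exceptional divisor $R$, such that $(W,E,G,R)$ is a fiber of one of them. Here we keep the same letters for strict transforms.

For rational numbers $0<t\ll\eta\ll1$, the pair $(X_2,(b+\eta)E+tG)$ is klt. Moreover $\eta E+tG-t\,h^*h_*G$ is a non-negative multiple of $E$. Therefore
\[
\vol\big(K_W+(b+\eta)E+tG+R\big)=\vol(\eta E+tG)=t^d\vol(h_*G).
\]
For fixed coefficients, the left side is constant in a log smooth family \cite[Theorem~1.8(3)]{HMX13}. For any two members we may use the same $\eta$ and $t$. So $\vol(h_*G)$ depends only on the family and on $b\in\frac1I\Zz\cap(0,1)$, and it takes finitely many values.
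\end{proof}

\subsection{Finiteness of polarized models}

The use of periods for statements of the following kind is due to Szendr\H{o}i \cite{Sze99}; see also \cite{Ser26}. We prove the version that we need.

\begin{prop}\label{prop finite}
Each crepant birational class contains only finitely many isomorphism classes of triples in $\cP(d,l,r)$.
\end{prop}

\begin{proof}
For $(X,B,H)\in\cP(d,l,r)$, the Weil divisor $lB$ has degree $-lK_X\cdot H^{d-1}\leq l(d+1)r$. So $\cP(d,l,r)$ is a bounded family.

Fix $(X,B)$. By Noetherian induction, it suffices to treat a family of such triples over a smooth irreducible base $S$, in which the fibers crepant birational to $(X,B)$ lie over a Zariski dense subset $T$. We must show that the fibers over a non-empty open set are isomorphic to each other. We may shrink $S$ and replace it by finite covers.

Let $k$ be the least positive integer with $k(K_X+B)\sim0$, and let $\omega$ be the corresponding $k$-canonical form. Adjoining $\omega^{1/k}$ and resolving gives a smooth projective variety $W$ on which $\omega^{1/k}$ is a holomorphic $d$-form. Its birational class depends only on the crepant birational class of $(X,B)$. Performing the construction in the family gives a smooth projective family $\{W_s\}_{s\in S}$ with an action of $\mu_k$, such that $W_s$ is birational to $W$ for $s\in T$.

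Let $V\subset H^d(W,\Zz)/\mathrm{torsion}$ be the smallest saturated Hodge substructure whose complexification contains $H^{d,0}(W)$. It is contained in the primitive cohomology for every polarization. Together with the cup product it is a birational invariant, because a blow-up adds an orthogonal summand with no $(d,0)$-part. So for $s\in T$ there is an isometric embedding of Hodge structures
\[
u_s\colon V\to H^d(W_s,\Zz)_{\mathrm{prim}}/\mathrm{torsion}.
\]

The $u_s$ are integral Hodge classes of one fixed norm in a polarized variation of Hodge structure on $S$. By \cite[Theorem~1.1]{CDK95}, such classes form an algebraic variety which is finite over $S$. As $T$ is dense, after a finite cover some $u_s$ extends to a global flat Hodge class. Its image contains $H^{d,0}(W_s)$ for every $s$, by dimension. Hence the bundle $H^{d,0}(W_s)$ is flat and trivial, and so is the $\mu_k$-eigenline spanned by $\omega^{1/k}$.

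The moduli part of the family is the canonical extension of this eigenline \cite[Lemma~5.2]{Amb04}, so it is numerically trivial. By \cite[Theorem~3.3]{Amb05}, after a generically finite base change and shrinking, the family is pulled back from one with big moduli part, compatibly with moduli parts. The base of the latter family must be a point. So the family of pairs is a product over a non-empty open set. The polarization is constant as well, because $H^1(\mathcal O)=0$ for a rationally connected variety with klt singularities.
\end{proof}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm chain}]
We argue by induction on $d$, for all $\epsilon$ and $v$ at once. The case of a point is trivial.

\medskip

{\bf Case 1.} $K_X$ is not pseudo-effective.

By a \emph{fibration of $X$} we mean a diagram $\varphi=(X\dashrightarrow Y\to Z_0)$, where the first map is a birational contraction to a $\Qq$-factorial variety, and the second is a contraction of Fano type with $\dim Z_0<\dim X$. For each $\varphi$ fix a neat model $f\colon Y\to Z$. Then $Z$ is rationally connected and of $\delta$-CY type.

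For $c\geq1$, let $\cN(\varphi,c)$ be the set of big Weil divisors $G$ on $X$ such that
\[
G_Y\preceq c\,(-K_Y+f^*A)
\]
for some big Weil divisor $A$ on $Z$ with $\vol(A)\leq c$.

\medskip

{\it Step 1. Any two members of $\cN(\varphi,c)$ are joined by a $c'$-chain, where $c'$ depends only on $d,\epsilon,c$.}

Let $G,G'$ be two members, with corresponding divisors $A,A'$ on $Z$. By induction there is a chain $A=A_0,\dots,A_k=A'$ with all $\vol(A_{i-1}+A_i)$ bounded. Put $G_i=(-K_Y+f^*A_i)^\sharp$. By \eqref{eq sharp},
\[
(G_{i-1}+G_i)_Y\preceq 2m\big(-K_Y+f^*(A_{i-1}+A_i)\big),\qquad (G+G_0)_Y\preceq(c+m)(-K_Y+f^*A),
\]
and similarly for $G_k+G'$. By Lemma~\ref{lem volume}, the right sides have bounded volume. So $G,G_0,\dots,G_k,G'$ is the required chain.

\medskip

For a big $\Qq$-divisor $G$ on $X$, let $s(G)$ be the largest $s$ such that $G+sK_X$ is pseudo-effective. It is positive and finite, and it is rational by \S\ref{sec gpair} and \cite[Corollary~1.1.5]{BCHM10}. The divisor $D(G)=G+s(G)K_X$ is not big. Let $X\dashrightarrow Y$ be a good minimal model of $D(G)$, and let $Y\to Z_0$ be the map to its ample model. Then $-s(G)K_Y\sim_{\Qq,Z_0}G_Y$ is big over $Z_0$. So we obtain a fibration $\varphi(G)$ of $X$.

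\medskip

{\it Step 2. There is $N_1\in\cN(\varphi(N),c)$, with $c$ bounded, such that $\vol(N+N_1)\leq 2^dv$.}

Put $j=\lceil s(N)\rceil-1$ and $N_1=N+jK_X$. This is a big Weil divisor, because $0\leq j<s(N)$. As $-K_X$ is pseudo-effective, $N_1\preceq N$, which gives the volume estimate. Moreover
\[
D:=D(N)=N_1+sK_X\quad\text{with } 0<s\leq1 .
\]

Let $f\colon Y\to Z$ be the neat model of $\varphi(N)$. Then $D_Y\sim_\Qq f^*L$ with $L$ nef and big. By Lemma~\ref{lem descend}, there are a bounded $q$ and a Weil divisor $A\sim_\Qq qL$. We have
\[
(N_1)_Y=D_Y-sK_Y\preceq -K_Y+f^*A .
\]

It remains to bound $\vol(L)$. Let $e=\dim Z$. Take a common resolution $p\colon W\to X$ of $X$ and $Y$ on which the moving part $P$ of $|mN|$ is free. Let $g\colon W\to Z$ be the induced morphism. Then $P\preceq mp^*N$ and $g^*L\preceq p^*D\preceq p^*N$. Hence
\[
L^e\leq P^{\dim X-e}\cdot(g^*L)^e\leq (P+g^*L)^{\dim X}\leq(m+1)^dv .
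\]

\medskip

{\it Step 3. Let $\varphi=(X\dashrightarrow Y\to Z_0)$ and $\psi=(X\dashrightarrow Y'\to T_0)$ be fibrations of $X$. Suppose that $Y\dashrightarrow Y'$ is a birational contraction and that there is a compatible contraction $T_0\to Z_0$. Then $\cN(\varphi,c)\cap\cN(\psi,c)\neq\emptyset$ for some $c$ depending only on $d,\epsilon$.}

Let $f\colon Y\to Z$ and $f'\colon Y'\to T$ be the neat models. Since $-K_{Y'}$ is big over $Z_0$, so is $-K_T$ by \S\ref{sec FT}. If $\dim T>\dim Z_0$, let $g\colon T\dashrightarrow Z'$ be given by a neat model of $T\to Z_0$. Otherwise let $Z'=T$ and let $g$ be the identity.

In both cases the prime divisors of $Z'$ are the restrictions to $\Cc(Z_0)$ of those of $Y'$. The prime divisors of $Z$ are the restrictions of those of $Y$. So $Z\dashrightarrow Z'$ is a birational contraction.

By Theorem~\ref{thm birkar}(3) and (4), there is a big Weil divisor $A_0$ of bounded volume on $Z'$. Put
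\[
A=A_0^\sharp\ \text{ on } Z,\qquad A'=-K_T+g^*A_0\ \text{ on } T.
\]
Both are big Weil divisors of bounded volume. For $A$ this is \eqref{eq sharp}. For $A'$ it is Lemma~\ref{lem volume}, or Theorem~\ref{thm birkar}(1) when $g$ is the identity.

The coefficient of $f^*A$ along a prime divisor of $Y'$ depends only on $A_{Z'}$. As $-K_T$ is pseudo-effective, we get
\[
(f^*A)_{Y'}=f'^*g^*A_{Z'}\preceq m f'^*g^*A_0\preceq mf'^*A' .
\]
Therefore $G=(-K_Y+f^*A)^\sharp$ satisfies
\[
G_Y\preceq m(-K_Y+f^*A)\quad\text{and}\quad G_{Y'}\preceq m^2(-K_{Y'}+f'^*A').
\]
So $G$ belongs to both sets for a bounded $c$.

\medskip

{\it Step 4. We finish Case 1.}

For $u\in[0,1]$ put $N^u=(1-u)N+uN'$. Apply \cite[Corollary~1.1.5]{BCHM10} to the divisors $N^u+sK_X$, as allowed by \S\ref{sec gpair}. We obtain rational numbers $0=u_0<\dots<u_k=1$ and birational contractions $X\dashrightarrow Y_i'$ to $\Qq$-factorial varieties with the following properties for $u\in[u_{i-1},u_i]$:
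\begin{itemize}
\item $D(N^u)$ depends linearly on $u$, and
\item $Y_i'$ is a weak log canonical model of $D(N^u)$.
\end{itemize}

Put $D_i=D(N^{u_i})$ and $\varphi_i=\varphi(N^{u_i})=(X\dashrightarrow Y_i\to Z_i)$. The divisors $D_{i-1}$ and $D_i$ are semi-ample on $Y_i'$, and their sum is not big. The sum defines a contraction $Y'_i\to T_i$, and $T_i$ has contractions to both $Z_{i-1}$ and $Z_i$. As before, $\psi_i=(X\dashrightarrow Y_i'\to T_i)$ is a fibration of $X$.

The divisors contracted by $X\dashrightarrow Y_i$ are the divisorial components of the stable base locus of $D_i$. They are also contracted by $X\dashrightarrow Y_i'$, because $Y'_i$ is a weak log canonical model on which $D_i$ is semi-ample. So $Y_i\dashrightarrow Y_i'$ is a birational contraction. The same holds for $Y_{i-1}\dashrightarrow Y'_i$.

By Steps 2 and 3, there is one bounded $c$ such that consecutive sets in the list
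\[
\cN(\varphi_0,c),\ \cN(\psi_1,c),\ \cN(\varphi_1,c),\ \dots,\ \cN(\psi_k,c),\ \cN(\varphi_k,c)
\]
meet, and such that $N$ and $N'$ are joined by $2^dv$-chains to the first and last sets. Step 1 now joins $N$ to $N'$. The bound obtained does not depend on $k$.

\medskip

{\bf Case 2.} $K_X$ is pseudo-effective.

Since $-K_X$ is pseudo-effective too, $K_X\equiv0$. So $IK_X\sim0$ by Theorem~\ref{thm birkar}(5). The variety $X$ is not canonical, since a resolution of it is uniruled. Let $h\colon X_1\to X$ be a $\Qq$-factorial model extracting a single divisor $E$ with $a(E,X,0)<1$. Then
\[
K_{X_1}+bE=h^*K_X,\qquad b>0 .
\]
The pair $(X_1,bE)$ is $\epsilon$-lc and $K_{X_1}$ is not pseudo-effective.

The big Weil divisors $\lceil h^*N\rceil$ and $\lceil h^*N'\rceil$ have volume at most $v$. By Case 1 they are joined by a chain $N_0,\dots,N_k$ with all $\vol(N_{i-1}+N_i)$ bounded. Put $G_i=h_*\Mob(mN_i)$. Then
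\[
G_{i-1}+G_i\preceq h_*\Mob\big(m(N_{i-1}+N_i)\big),
\]
and the right side has bounded volume by Lemma~\ref{lem contract}. Also $G_0\preceq mN$ and $G_k\preceq mN'$. So $N,G_0,\dots,G_k,N'$ is the required chain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm factor}]
Let $\phi\colon (X,B,H)\dashrightarrow(X',B',H')$ be crepant. The prime divisors of $X'$ have log discrepancy at most $1$ for $(X,B)$. So there is a $\Qq$-factorial crepant model $(Y,B_Y)$ with birational contractions to $X$ and $X'$ inducing $\phi$. It is $\frac1l$-lc.

Let $N,N'$ be the strict transforms on $Y$ of general members of $|H|,|H'|$. They are big of volume at most $r$. By Theorem~\ref{thm chain}, there is a $v'$-chain $N=N_0,\dots,N_k=N'$ with $v'$ bounded.

Put $G_i=\Mob(mN_i)$, and let $(X_i,B_i)$ be a minimal model of $G_i$. The map $Y\dashrightarrow X_i$ is small. By Theorem~\ref{thm polarized}, there is a very ample divisor $H_i$ on $X_i$ with $H_i^d$ and $G_i\cdot H_i^{d-1}$ bounded. The Khovanskii--Teissier inequalities then bound $H_i\cdot G_i^{d-1}$. As $G_i^d\geq1$, \eqref{eq siu} gives
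\[
H_i\preceq cG_i\preceq cmN_i
\]
with $c$ bounded. By \eqref{eq degree}, every map in the factorization
\[
X\dashrightarrow X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_k\dashrightarrow X'
\]
of $\phi$ has bounded degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Let $r'$ be given by Theorem~\ref{thm factor}. The triples in $\cP(d,l,r')$, embedded by their complete linear systems, are parametrized by a subset $S$ of a finite union of products of Chow varieties. For a positive integer $c$, let $R_c\subset S\times S$ consist of the pairs related by a crepant birational map of degree at most $c$.

Both $S$ and $R_c$ are constructible. Indeed, graphs of degree at most $c$ are also parametrized by finitely many Chow varieties. After stratification, the varieties, their boundaries and the graphs have simultaneous log resolutions. On a stratum, rational connectedness and the numerical discrepancies are constant. The relation $l(K_X+B)\sim0$ is the triviality of a line bundle on the resolution, and being crepant is an equality of discrepancies. One concludes by Chevalley's theorem. Isomorphism of triples is projective equivalence, which is constructible too.

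Write $R_c(s)=\{s'\mid (s,s')\in R_c\}$. Let $S_c$ be the set of $s\in S$ such that
\begin{itemize}
\item $s\in R_c(s)$,
\item $R_{r'}(s')\subset R_c(s)$ for all $s'\in R_c(s)$, and
\item $R_c(s)$ meets at most $c$ isomorphism classes.
\end{itemize}
By Chevalley's theorem, $S_c$ is constructible. By Proposition~\ref{prop finite}, for each $s$ and all large $c$, the set $R_c(s)$ is the whole crepant birational class of $s$ in $S$, and $s\in S_c$. So the countably many sets $S_c$ cover $S$. As $\Cc$ is uncountable, finitely many of them do. Let $C_0$ be the largest index needed.

Let $s\in S_c$ with $c\leq C_0$ represent a member of $\cP(d,l,r)$. By Theorem~\ref{thm factor} and the first two conditions, $R_c(s)$ contains every member of $\cP(d,l,r)$ which is crepant birational to it. This proves (1), and the third condition gives (3).

For (2), use Theorem~\ref{thm factor} to write $\phi\in\Bir(X,B)$ as $\phi_k\circ\dots\circ\phi_1$, where $\phi_i\colon X_{i-1}\dashrightarrow X_i$ has degree at most $r'$ and $X_0=X_k=X$. By (1) for $\cP(d,l,r')$, there are crepant birational maps $\psi_i\colon X_i\dashrightarrow X$ of bounded degree. Take $\psi_0=\psi_k=\mathrm{id}$. Then $\phi$ is the product of the elements $\psi_i\circ\phi_i\circ\psi_{i-1}^{-1}$ of $\Bir(X,B)$, which have bounded degree by \S\ref{sec volumes}.
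\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor decidable}]
By \cite[Theorem~1.4]{BDCS20} or \cite[Theorem~1.2]{HJ22}, there is $r=r(d,l)$ such that every pair in question is crepant birational to a member of $\cP(d,l,r)$. Let $S$ be the constructible set parametrizing $\cP(d,l,r)$. By Theorem~\ref{thm main}(1), crepant birational equivalence is a constructible subset $R\subset S\times S$. Both sets are stable under $\operatorname{Aut}(\Cc)$, so they are defined by finitely many equations and inequations over $\Qq$. These equations are part of the algorithm. By the Nullstellensatz, equivalence over $\overline{\Qq}$ and over $\Cc$ agree.

Given $(X,B)$, compute an $l$-canonical form $\omega$ with divisor $-lB$. Enumerate the birational maps over $\overline\Qq$ from $X$ to normal projective varieties $X'$ of degree at most $r$. Stop when $(X',-\frac1l\operatorname{div}_{X'}\omega)$ lies in $S$; this happens by the choice of $r$. Do the same for the second pair, and test whether the two resulting points are related by $R$.
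\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor cremona}]
Put $b=\frac{d+1}{e}$, and let $W$ resolve a Cremona transformation taking $D$ to $D'$, with projections $p,q$. Let $D_W$ be the common strict transform. Then
\[
K_W+bD_W=p^*(K_{\Pp^d}+bD)+E=q^*(K_{\Pp^d}+bD')+E',
\]
where $E,E'\geq0$ and $E$ is $p$-exceptional. As $E\sim_\Qq E'$, we have $E=E'$. So the transformation is crepant.

By Theorem~\ref{thm main}(1) for $\cP(d,e,1)$, there is a crepant birational map of bounded degree between the two pairs. It takes $D$ to $D'$, because these are the only divisors of log discrepancy less than $1$.
\end{proof}

\begin{rem}\label{rem abelian}
Theorem~\ref{thm main}(1) fails for abelian surfaces. Let $\mathfrak a$ be an ideal in the ring of integers $\mathcal O$ of an imaginary quadratic field. Since $\mathfrak a\oplus\mathfrak a^{-1}\simeq\mathcal O^2$, the surfaces $\Cc/\mathfrak a\times\Cc/\mathfrak a^{-1}$ and $(\Cc/\mathcal O)^2$ are isomorphic. As products of plane cubics, both have degree $18$.

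An isomorphism of bounded degree gives an isogeny $\Cc/\mathcal O\to\Cc/\mathfrak a$ of bounded degree. Hence it gives an ideal of bounded norm in the class of $\mathfrak a^{-1}$. The number of ideals of bounded norm is bounded independently of the field, while class numbers are unbounded. So no uniform bound exists.
\end{rem}

\end{document}
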